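\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newcommand{\prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\numberwithin{equation}{section}

\title{Critical exponents for spatial inhomogeneous random graphs with infinite third moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical exponents of the susceptibility, the cluster size and the percolation probability for scale-free percolation, the spatial version of the rank-1 inhomogeneous random graph. The result holds in every dimension, for an explicit range of long-range kernels, and needs no small parameter. Without geometry, the third moment of the degrees decides whether the critical behavior is that of the Erd\H{o}s-R\'enyi random graph. We show that this rule fails in space. The Erd\H{o}s-R\'enyi exponents persist for some degree distributions with infinite third moment. For heavier tails the exponents differ from the rank-1 ones, depend on the dimension, and are given by a root of an explicit quadratic equation. The reason is that most edges of a vertex of large weight are redundant at criticality, to an extent that is itself governed by the critical exponents. The proof solves this self-consistent problem by a contraction argument.
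\end{abstract}

\noindent{\bf MSC2020 subject classification.} 60K35, 05C80, 82B27.

\section{Introduction}

\subsection{Model}\label{sec-mod}

We study \emph{scale-free percolation}, introduced by Deijfen, van der Hofstad and Hooghiemstra \cite{DHH}. The vertex set is $\Z^d$, $d\ge1$, and the vertices carry i.i.d.\ weights $W_x\ge1$, distributed as $W$. Given the weights, distinct vertices $x$ and $y$ are joined, independently over pairs, with probability
\begin{equation}\label{pxy}
p_{xy}=1-\exp\Big(-\frac{\lambda W_xW_y}{|x-y|^{\alpha}}\Big),\qquad \alpha=d+\sigma .
\end{equation}
Replacing $|x-y|^\alpha$ by the total weight of a finite vertex set gives the rank-1 model of Norros and Reittu \cite{NR}. Unless stated otherwise, probabilities and expectations include the average over the weights. Let $\CC(x)$ be the cluster of $x$, and put
\[
\theta(\lambda)=\prob_\lambda(|\CC(0)|=\infty),\qquad \lambda_c=\inf\{\lambda:\theta(\lambda)>0\}.
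\]
We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Constants may depend on $d$, $\sigma$, the law of $W$ and any auxiliary exponents that have been fixed. We impose three conditions.

\paragraph{(a) Power-law weights.} For some $\tau$, $\prob(W\ge w)\asymp w^{-(\tau-1)}$ for $w\ge1$.
\paragraph{(b) Long-range kernel.} $0<\sigma<\min\{2,d/3\}$.
\paragraph{(c) Lower bound on the tail exponent.} $\tau>3+2\sigma/(d-\sigma)$.

\medskip
In every dimension and for every $\tau>3$, conditions (b) and (c) hold for all small $\sigma$. Let $\bar a$ be the larger root of
\begin{equation}\label{quad}
(d-\sigma)a^2-\big((\tau-3)d+3\sigma\big)a+(\tau-3)\sigma=0,
\end{equation}
and let $a_*=\min\{1,\bar a\}$. Then $a_*<1$ precisely when
\begin{equation}\label{taustar}
\tau<\tau_*:=4-\frac{3\sigma}{d-\sigma}.
\end{equation}
The following is our main result.

\begin{Theorem}[The critical exponents]\label{thm-main}
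Under conditions {\rm(a)}, {\rm(b)} and {\rm(c)}, we have $0<\lambda_c<\infty$, and, as $\eps\downarrow0$ and $n\to\infty$,
\begin{align}
\E_{\lambda_c-\eps}|\CC(0)|&\asymp\eps^{-1},\label{exp-gamma}\\
\prob_{\lambda_c}(|\CC(0)|\ge n)&=n^{-1/\delta+o(1)},\qquad \delta=1+a_*,\label{exp-delta}\\
\theta(\lambda_c+\eps)&=\eps^{1/a_*+o(1)}.\label{exp-beta}
\end{align}
If $\tau>\tau_*$, then moreover $\prob_{\lambda_c}(|\CC(0)|\ge n)\asymp n^{-1/2}$.
\end{Theorem}

For example, $d=1$, $\sigma=1/10$ and $\tau=7/2$ give $\delta=(26+\sqrt{46})/18$.

For Pareto weights, the degree $D$ of a vertex satisfies $\prob(D>k)=k^{-\gamma+o(1)}$ with $\gamma=\alpha(\tau-1)/d$; see \cite{DHH}. A critical rank-1 graph with this degree tail has $\delta=\min\{\gamma-1,2\}$; see \cite{CbAH,Hof}. The next corollary compares the two models.

\begin{Corollary}[The third moment is not the dividing line]\label{cor-main}
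Let the weights be Pareto and let $0<\sigma<\min\{2,d/6\}$. Both of the following ranges of $\tau$ are non-empty.
\begin{itemize}
\item[\rm(i)] If $3+2\sigma/(d-\sigma)<\tau<\tau_*$, then $\gamma-1<\delta<2$.
\item[\rm(ii)] If $\tau_*<\tau<1+3d/\alpha$, then $\E[D^3]=\infty$, and yet $\prob_{\lambda_c}(|\CC(0)|\ge n)\asymp n^{-1/2}$.
\end{itemize}
\end{Corollary}

\subsection{Overview of the proof}\label{sec-over}

We introduce the objects of the proof, and then explain informally where \eqref{quad} comes from. From now on $b=\tau-1$, so that $b>2$.

\paragraph{Cut-off graphs.} Let $J(x)=|x|^{-\alpha}$ for $x\neq0$ and $J(0)=0$. For $r\in[1,\infty]$, let $J_r=(J-r^{-\alpha})_+$, and let $\GG_r$ be the graph with edge probabilities $1-\exp(-\lambda W_xW_yJ_r(x-y))$. Thus $\GG_1$ has no edges and $\GG_\infty$ is the model \eqref{pxy}. Write $\CC_r(x)$ for the clusters of $\GG_r$, and $W(C)=\sum_{x\in C}W_x$. Define
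\begin{align*}
T_r(x)&=\E\big[W_0W_x\one\{x\in\CC_r(0)\}\big],&\chi_r&=\textstyle\sum_xT_r(x),\\
A_r(x;w)&=\E\big[W_x\one\{x\in\CC_r(0)\}\mid W_0=w\big],&u_r(w)&=\textstyle\sum_xA_r(x;w),\\
M_r(h)&=\E\big[W_0\big(1-e^{-hW(\CC_r(0))}\big)\big].
\end{align*}
We omit the subscript when $r=\infty$. The conditioning on $W_0=w$ means that we set $W_0$ equal to $w$. So $u_r(w)$ is the expected cluster weight of a \emph{hub} of weight $w$. We call $u_r(w)/\chi_r$, for large $r$, the \emph{effective weight} of the hub. Put
\begin{equation}\label{maps}
\kappa(a)=1-\frac{\sigma}{d-\sigma/a},\qquad \mathsf a(k)=\min\Big\{1,\frac bk-2\Big\}.
\end{equation}
The central step is the following theorem.

\begin{Theorem}[The effective weight of a hub]\label{thm-hub}
Assume {\rm(a)}, {\rm(b)} and {\rm(c)}, and let $\lambda=\lambda_c$. Then $\chi_r\asymp r^\sigma$. For every $\eta>0$, all $r\in[1,\infty)$ and all large $w$,
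\[
w^{\kappa(a_*)-\eta}\chi_r\lesssim u_r(w)\lesssim w+w^{\kappa(a_*)+\eta}\chi_r .
\]
\end{Theorem}

A hub has about $w^{d/\alpha}$ neighbors, and $\kappa(a_*)<d/\alpha$. Its effective weight is therefore of smaller order than its degree.

\paragraph{Heuristic derivation of Theorem \ref{thm-main}.} Suppose that the effective weight of a hub is $w^k$. The effective weights then have tail exponent $b/k$, and a rank-1 graph with these weights would have
\begin{equation}\label{heur1}
M(h)\approx h^{1/(1+a)},\qquad a=\mathsf a(k).
\end{equation}

Conversely, suppose that $M(h)\approx h^{1/(1+a)}$. A hub acts on the ball of radius $r$ around it as an external field of strength $wr^{-\alpha}$. It thus collects a total weight of about $r^dM(wr^{-\alpha})$. This is less than its own weight until $r$ reaches $\rho=w^{1/(d-\sigma/a)}$. Edges of the hub that are much shorter than $\rho$ lead repeatedly into the same clusters, and add little. The longer edges number about $w\rho^{-\sigma}$, and they act independently. Hence
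\begin{equation}\label{heur2}
k=\kappa(a).
\end{equation}

Eliminating $k$ from \eqref{heur1} and \eqref{heur2} gives $a=a_*$. We shall prove one-sided versions of these implications. An upper bound on effective weights gives a lower bound on them. A lower bound gives an upper bound on $M$, and this gives a new upper bound on effective weights. Since $\mathsf a\circ\kappa$ is a contraction on the relevant interval, the bounds meet.

Section \ref{sec-chi} studies $\chi_r$, Section \ref{sec-hub} carries out this argument, and Section \ref{sec-end} deduces the critical exponents.

\subsection{Discussion}

\paragraph{Comparison to rank-1 graphs.} Bhamidi, van der Hofstad and van Leeuwaarden \cite{BHL1} showed that critical rank-1 graphs with finite third moments have the scaling limit found by Aldous \cite{Ald} for the Erd\H{o}s-R\'enyi random graph. For power laws with infinite third moment they found a different limit \cite{BHL2}. In both cases the largest clusters in a graph on $n$ vertices have size of order $n^{\delta/(\delta+1)}$, with $\delta=\min\{\gamma-1,2\}$. Aldous's limit has since been obtained far beyond rank 1, for instance for graphs converging to an $L^3$ graphon \cite{BBBSW} and for the hypercube \cite{BBN}. It is natural to expect that geometry leaves the rank-1 dichotomy intact in high enough dimension. Corollary \ref{cor-main} shows that it does not, however large $d/\sigma$ is. The rank-1 exponents are recovered only in the limit $\sigma/d\to0$.

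\paragraph{Earlier work on spatial models.} The critical behavior of \eqref{pxy} was left open in \cite{DHH}. Deprez, Hazra and W\"uthrich \cite{DHW} proved that $\theta(\lambda_c)=0$ when $\alpha<2d$ and $\gamma>2$. For constant weights, mean-field exponents were obtained by the lace expansion for spread-out kernels \cite{HHS}, and without a small parameter by Hutchcroft; see \cite{Hut1} and the survey \cite{Hut2}. For marked random connection models, Dickson and Heydenreich \cite{DH} verified a triangle condition under suitable assumptions, and Caicedo and Dickson \cite{CD} derived mean-field exponents from it. These results give $\delta=2$. To our knowledge, Theorem \ref{thm-main} is the first determination of critical exponents for \eqref{pxy} with infinite third moments.

\paragraph{Origin of the methods.} Following the susceptibility as a function of the cut-off $r$ is an idea of Hutchcroft \cite{Hut1}. Lemma \ref{lem-two} is a fractional-moment version of the triangle estimate of Aizenman and Newman \cite{AN}. Inequality \eqref{burgers} is an integrated form of an inequality of Aizenman and Barsky \cite{AB}. The entropy bound in Lemma \ref{lem-mag} goes back to Newman \cite{New}; see also \cite{Hut0}. The final renormalization step uses \cite{NS}. What is new here is the effective weight, and the closed system of inequalities that determines it.

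\paragraph{The role of conditions (a)--(c).} Condition (c) can be written as $d>\sigma(\tau-1)/(\tau-3)$. This is the long-range analogue of the upper critical dimension proposed for scale-free networks in the physics literature \cite{Wu}. We do not claim that it is sharp. Since hubs are weaker than their weights suggest, we expect that it can be relaxed. For $\sigma>2$ clusters spread diffusively, and we expect \eqref{heur2} to change. When $\tau\le\tau_*$ we do not remove the $o(1)$ in \eqref{exp-delta}. We also do not prove a scaling limit for the largest clusters of finite versions of the model.

\section{The susceptibility of the cut-off graphs}\label{sec-chi}

Let
\[
\lambda_T=\sup\{\lambda:\chi(\lambda)<\infty\}\le\lambda_c .
\]
We work at $\lambda_T$, and prove in Section \ref{sec-end} that $\lambda_T=\lambda_c$. We use the following classical fact, which is due to Newman and Schulman \cite{NS} for $d=1$ (where $\alpha<2$ by (b)) and follows from a Peierls argument for $d\ge2$.

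\begin{quote}
(NS) There are $p<1$ and $B<\infty$ such that independent site-bond percolation on $\Z^d$, with sites open with probability $p$ and bonds $\{i,j\}$ open with probability $1-\exp(-B|i-j|^{-\alpha})$, has an infinite cluster.
\end{quote}

As $W\ge1$, this gives $\lambda_c<\infty$. Lemma \ref{lem-spr} below gives $\lambda_T>0$. We always take $\lambda\in[\lambda_T/2,2\lambda_T]$, and constants are uniform in $\lambda$.

Put $a_0=\min\{1,b-2\}$. Conditions (b) and (c) imply $\sigma<da_0/(2+a_0)$. So we can fix $a_1\in(0,a_0)$ and $\eta_1>0$ such that
\begin{equation}\label{room}
\sigma+2\eta_1<\frac{da}{2+a}\qquad\text{for all }a\ge a_1 .
\end{equation}
Note that $\E[W^{2+a_1}]<\infty$.

Norms $\|\cdot\|_p$ and convolutions are those of $\Z^d$. Let $\Lambda_r=\{x:0<|x|\le r\}$. For $s\le r$, let $I_{s,r}=\lambda(J_r-J_s)$ and $\eps_s=\|I_{s,\infty}\|_1$. Then
\begin{equation}\label{Ibound}
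\eps_s\asymp s^{-\sigma},\qquad -\frac{d\eps_s}{ds}\asymp s^{-\sigma-1},\qquad \|I_{s,r}\|_p\lesssim s^{-\sigma-d(1-1/p)},
\end{equation}
and $\partial_sJ_s$ is a multiple of the indicator of $\Lambda_s$.

\subsection{Basic inequalities}

We use two properties of the model repeatedly.

\paragraph{Disjoint paths.} The graph is a function of independent variables, namely the weights and one uniform variable for each pair of vertices. So the van den Berg--Kesten--Reimer inequality \cite{BK,Rei} applies: the probability that events occur on disjoint sets of these variables is at most the product of their probabilities. In particular, fix the weights of finitely many vertices, and ask for paths between given pairs of them. Require the paths to be edge-disjoint, with interiors that are disjoint and avoid the fixed vertices. The probability of this is at most the product of the connection probabilities, each conditioned on the weights of its own endpoints only. We refer to this as BK.

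\paragraph{The graph outside a cluster.} Condition on a finite cluster $\CC_r(0)=C$ and on its weights, and let $\varphi(v)=\lambda\sum_{x\in C}W_xJ_r(x-v)$. The weights outside $C$ remain independent, and the law of $W_v$ is tilted by $e^{-W_v\varphi(v)}$. Given the weights, the edges outside $C$ have their original law. The weighted graph outside $C$ is therefore stochastically smaller than an unconditioned copy. It is stochastically larger than an unconditioned copy from which $C$ is deleted and every other vertex $v$ is deleted with probability $1-e^{-W_v\varphi(v)}$.

\medskip
Given a function $h\ge0$ on $\Z^d$, we \emph{mark} each vertex $x$ with probability $1-e^{-W_xh(x)}$. A cluster is marked if it contains a marked vertex.

\begin{Lemma}[Sprinkling]\label{lem-spr}
Let $K,I\ge0$ be symmetric summable functions on $\Z^d$. Let $\GG$ and $\GG'$ have edge probabilities $1-e^{-W_xW_yK(x-y)}$ and $1-e^{-W_xW_y(K+I)(x-y)}$. Define $T,A,\chi,M$ for $\GG$ as above, and use primes for $\GG'$. Then
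\begin{gather}
A'(\cdot\,;w)\le A(\cdot\,;w)+A(\cdot\,;w)*I*T',\qquad T'\le T+T*I*T',\label{spr1}\\
T'\le\sum_{j\ge0}T*(I*T)^{*j},\label{spr2}\\
M'(h)\le M\big(h+\|I\|_1M'(h)\big).\label{burgers}
\end{gather}
The expected total weight of the marked clusters in $\GG'$ is at most $1+\|I\|_1\chi'$ times that in $\GG$.
\end{Lemma}

\begin{proof}
Obtain $\GG'$ from $\GG$ by adding each edge $xy$ with probability $1-e^{-W_xW_yI(x-y)}\le W_xW_yI(x-y)$. Split a self-avoiding path at its first added edge, and apply BK. This gives \eqref{spr1} and the last claim. Splitting at all added edges gives \eqref{spr2}.

For \eqref{burgers}, use marks with constant $h$, and condition on the cluster $C$ of $0$ in $\GG$ and on its weights. We may assume that $C$ is finite. Let $Y_v$ be the indicator that $v\notin C$ is connected to a marked vertex in $\GG'\setminus C$. Then $\E[W_vY_v\mid C]\le M'(h)$. By Jensen's inequality, the conditional probability that the cluster of $0$ in $\GG'$ is unmarked is
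\[
e^{-hW(C)}\,\E\Big[\exp\Big(-\sum_{x\in C}\sum_{v\notin C}W_xI(x-v)W_vY_v\Big)\,\Big|\,C\Big]\ge e^{-(h+\|I\|_1M'(h))W(C)} .
\]
Subtract from $1$, multiply by $W_0$ and take expectations.
\end{proof}

By \eqref{spr2}, $\chi'\le\chi/(1-\|I\|_1\chi)$ whenever $\|I\|_1\chi<1$. It follows that $\chi_r$ is locally Lipschitz in $r$ and $\lambda$ where it is finite, and that it can only become infinite by diverging. It also follows that $\lambda_T>0$ and $\chi(\lambda_T)=\infty$.

Let $\delta_0$ be the indicator of the origin, and put $\Theta_r=(\delta_0+\lambda J_r)*(\delta_0+T_r)*(\delta_0+\lambda J_r)$. Since $T_r(0)\ge1$, we have $\|\Theta_r\|_p\lesssim\|T_r\|_p$. Taking $K=0$ in \eqref{spr1} gives
\begin{equation}\label{raw}
A_r(\cdot\,;w)+A_r(\cdot\,;w)*\lambda J_r\le w\Theta_r,\qquad u_r(w)\lesssim w\chi_r .
\end{equation}
When $\chi_r<\infty$, we have $\chi_r\le w_0^2\,\E|\CC_r(0)|+2\E[Wu_r(W);W>w_0]$. By \eqref{raw}, the last term is at most $\chi_r/2$ for a large constant $w_0$. Hence
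\begin{equation}\label{unweighted}
\E|\CC_r(0)|\asymp\chi_r .
\end{equation}

Finally, suppose that $v\in\CC_r(y)$ and that this cluster is marked. Then some vertex $z$ has three disjoint paths, possibly of length zero, to $y$, to $v$ and to a marked vertex. Conditioning on $W_z$ and applying BK, we obtain
\begin{equation}\label{spine}
\E\big[W_yW(\CC_r(y));\,\CC_r(y)\text{ is marked}\big]\le\sum_z\E\Big[A_r(y-z;W)\,u_r(W)\min\big\{1,(h*A_r(\cdot\,;W))(z)\big\}\Big].
\end{equation}

\subsection{The flow of the susceptibility}

The next lemma shows that two clusters with well-separated roots rarely interfere. The usual triangle diagram would involve $\E[W^3]$, so we raise one of its three lines to the power $a_1$.

\begin{Lemma}[Two clusters]\label{lem-two}
Suppose that $\chi_r<\infty$, and let $\rho\ge1$ and $1\le p\le1+a_1/2$. Then
\[
\frac1{|\Lambda_\rho|}\sum_{y\in\Lambda_\rho}\E\big[W_0W(\CC_r(0))\,W_yW(\CC_r(y));\,y\notin\CC_r(0)\big]
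\ge\chi_r^2\Big(1-C\|T_r\|_p^{2+a_1}\rho^{-d(\frac{2+a_1}p-2)}\Big).
\]
\end{Lemma}

\begin{proof}
We drop the subscript $r$. Condition on $\CC(0)$ and its weights. Bound the cluster of $y$ from below by its cluster in an independent copy $\GG'$ with vertices deleted as described above. We realize the deletions by extra edges between the two copies, where $x$ and $z'$ are joined with probability $1-\exp(-\lambda W_xW'_{z'}J_r(x-z'))$. Without deletions, the expectation would equal $\chi^2$.

Consider a self-avoiding path from $0$ to some $v$ in $\GG$, and one from $y$ to some $v'$ in $\GG'$. Suppose that a vertex $z'$ of the second path is deleted. Then some vertex $z$ of the first path is joined to the site $z'$ by a path that is otherwise disjoint from the first one, and whose last edge may be an extra edge. Given $W_z=w$ and $W'_{z'}=w'$, the probability of such a connection is at most
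\[
\min\{1,ww'\Theta(z'-z)\}\le\big(ww'\Theta(z'-z)\big)^{a_1},
\]
by \eqref{raw} and since $w'\ge1$. Apply BK at $z$ and at $z'$, and sum over $v$ and $v'$. The loss caused by the deletions is at most
\[
\sum_{z,z'}\E\big[A(z;W)u(W)W^{a_1}\big]\,\E\big[A(z'-y;W)u(W)W^{a_1}\big]\,\Theta(z'-z)^{a_1}
\lesssim\chi^2\sum_{z,z'}\Theta(z)\Theta(z'-y)\Theta(z'-z)^{a_1}.
\]
Let $\nu$ be the uniform distribution on $\Lambda_\rho$. Averaged over $y$, the last sum becomes $\sum_x(\nu*\Theta*\Theta)(x)\Theta(x)^{a_1}$. By the inequalities of H\"older and Young, this is at most $\|\nu\|_{q}\|\Theta\|_p^{2+a_1}$, where $1/q=3-(2+a_1)/p$. Since $\|\nu\|_q\asymp\rho^{-d(1-1/q)}$, the lemma follows.
\end{proof}

Call a scale $r<\infty$ \emph{good} for $\lambda$ if $\chi_r(\lambda)\le r^{\sigma+\eta_1}$. We measure the cut-off $s$ by the time $t=\eps_1-\eps_s$, and a dot denotes the derivative with respect to $t$. Derivatives are understood almost everywhere.

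\begin{Proposition}[Good scales]\label{prop-good}
There are constants $r_0\le r_1$ with the following properties. If $r\ge r_0$ is good, then every $s\in[r_0,r]$ is good, and on this interval
\begin{equation}\label{flow}
\dot\chi_s\ge(1-Cs^{-2\eta_1})\chi_s^2\ge\tfrac12\chi_s^2 .
\end{equation}
If $r\ge r_1$ is good, then $\partial_\lambda\chi_r\ge c\chi_r^2$.
\end{Proposition}

\begin{proof}
By Russo's formula and translation invariance, the derivative of $\chi_s$ when the kernel $\lambda J_s$ is increased in the direction $I$ is at least
\begin{equation}\label{russo}
\sum_yI(y)\,\E\big[W_0W(\CC_s(0))\,W_yW(\CC_s(y));\,y\notin\CC_s(0)\big].
\end{equation}
For the derivative in $t$, the direction $I$ is the uniform distribution on $\Lambda_s$. Apply Lemma \ref{lem-two} with $p=1$ and $\rho=s$. The relative error is $C\chi_s^{2+a_1}s^{-da_1}$. By \eqref{room}, we obtain \eqref{flow} at every large $s$ for which $\chi_s\le2s^{\sigma+\eta_1}$.

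At such $s$, the derivative of $1/\chi_s$ in $s$ is at most $-cs^{-\sigma-1}$. So, if $r_0$ is large, $1/\chi_s-s^{-\sigma-\eta_1}$ is strictly decreasing on every subinterval of $[r_0,r]$ on which $\chi_s\le2s^{\sigma+\eta_1}$. This function is continuous, and it is non-negative at $s=r$. It is therefore non-negative on $[r_0,r]$.

For the last claim, \eqref{spr1} and \eqref{Ibound} give
\begin{equation}\label{dyadic}
\|T_{s'}-T_s\|_p\lesssim\chi_{s'}^2\,s^{-\sigma-d(1-1/p)}\qquad(s\le s').
\end{equation}
By \eqref{room}, we can choose $p<1+a_1/2$ with $d(1-1/p)>\sigma+2\eta_1$. Summing \eqref{dyadic} over dyadic scales between $r_0$ and $r$ gives $\|T_r\|_p\le C$. So for a large constant $\rho$, the right-hand side in Lemma \ref{lem-two} is at least $\chi_r^2/2$. For $r\ge2\rho$ we have $J_r\ge c\one_{\Lambda_\rho}$, and \eqref{russo} gives the claim.
\end{proof}

\begin{Proposition}[The critical susceptibility]\label{prop-crit}
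As $\eps\downarrow0$, $\chi(\lambda_T-\eps)\asymp1/\eps$. At $\lambda=\lambda_T$, every $r\ge r_0$ is good. Moreover, for $1\le s\le r<\infty$ and $p\in[1+a_1,2]$,
\begin{gather}
1\le\eps_r\chi_r\le1+Cr^{-2\eta_1},\qquad\text{so that}\quad\chi_r\asymp r^\sigma,\label{chi}\\
\|T_r-T_s\|_p\lesssim s^{\sigma-d(1-1/p)},\qquad u_r(w)\lesssim u_s(w)\chi_r/\chi_s .\label{crit2}
\end{gather}
\end{Proposition}

\begin{proof}
For $\lambda<\lambda_T$ all large scales are good, and hence so are all $r\ge r_0$. Integrate $\partial_\lambda\chi_r\ge c\chi_r^2$ and let $r\to\infty$. This gives $1/\chi(\lambda)\ge c(\lambda_T-\lambda)$. The reverse bound follows from \eqref{spr2}, since $\chi(\lambda_T)=\infty$.

Integrating \eqref{flow} from $r$ to $\infty$ gives $1/\chi_r\ge(1-Cr^{-2\eta_1})\eps_r$. By monotone convergence, this bound and the goodness of $r$ extend to $\lambda=\lambda_T$. The bound $\eps_r\chi_r\ge1$ again follows from \eqref{spr2} and $\chi(\lambda_T)=\infty$. This proves \eqref{chi}.

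The first bound in \eqref{crit2} is a geometric sum of the bounds \eqref{dyadic}, since $da_1/(1+a_1)>\sigma$. The second follows from $u_r\le u_s(1+\eps_s\chi_r)$, which is \eqref{spr1}.
\end{proof}

The next lemma is the first place where we use $\sigma<2$.

\begin{Lemma}[Locality]\label{lem-loc}
Let $\lambda\ge\lambda_T$, let $r\ge r_0$ be good, and put $\xi_r=(\chi_rr^{2-\sigma})^{1/2}$. Then, for all $R\ge0$,
\[
\sum_{|x|\ge R}T_r(x)\lesssim\chi_re^{-cR/\xi_r}.
\]
At $\lambda=\lambda_T$, this bound holds for all $r\ge1$, with $r$ in place of $\xi_r$.
\end{Lemma}

\begin{proof}
Let $z=c_0/\xi_r$ with $c_0$ small. By \eqref{chi}, $\xi_r\gtrsim r$, so we may assume that $zr\le1$. For $s\le r$, put
\[
\Delta_s=\sum_x\big(\cosh(zx_1)-1\big)T_s(x),
\]
so that $\Delta_1=0$. By \eqref{spr2}, $\Delta_s$ is locally Lipschitz until it diverges, and
\[
\dot\Delta_s\le(\chi_s+\Delta_s)^2(1+z^2s^2)-\chi_s^2 .
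\]
Write \eqref{flow} as $\dot\chi_s\ge(1-e_s)\chi_s^2$, with $e_s=1$ for $s<r_0$. The integral $\int e_s\chi_s\,dt$ is bounded, because its integrand is $O(s^{-\eta_1-1})\,ds$.

Consider $y_s=\Delta_s/\chi_s^2$, up to the first time at which $\Delta_s=\chi_s$ or $\int\Delta\,dt=1$. Until then,
\[
\dot y_s\le(2e_s\chi_s+\Delta_s)y_s+4z^2s^2 .
\]
Gronwall's inequality and $\sigma<2$ give $y_s\lesssim z^2r^{2-\sigma}=c_0^2/\chi_r$. Hence $\Delta_s\lesssim c_0^2\chi_s$. Also, by \eqref{flow},
\[
\int\Delta\,dt\lesssim\frac{c_0^2}{\chi_r}\int\chi_s^2\,dt\lesssim c_0^2 .
\]
For small $c_0$ the stopping time is therefore not reached, and $\Delta_r\le\chi_r$. The same holds for each coordinate, and Markov's inequality gives the bound. The last statement follows from \eqref{chi}, and from $T_r\le T_{r_0}$ for $r\le r_0$.
\end{proof}

\section{The effective weight of a hub}\label{sec-hub}

Throughout this section $\lambda=\lambda_T$. For $k>0$, consider the following two statements, in which $r\in[1,\infty)$ is arbitrary:
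\begin{align*}
&(\mathrm U_k)\qquad u_r(w)\lesssim w+w^k\chi_r\quad\text{for all }w\ge1,\\
&(\mathrm L_k)\qquad u_r(w)\gtrsim w^k\chi_r\quad\text{for all large }w.
\end{align*}
By \eqref{raw}, $(\mathrm U_1)$ holds. The function $u_r$ is increasing. It is also subadditive, since the edges of a hub of weight $w+w'$ are the union of those of two hubs with weights $w$ and $w'$. By \eqref{room}, $0<\kappa(a)<1$ for $a\ge a_1$.

\begin{Lemma}[An upper bound gives a lower bound]\label{lem-low}
Suppose that $(\mathrm U_k)$ holds, and that $a\in[a_1,1]$ satisfies $k(2+a)<b$. Then $(\mathrm L_{\kappa(a)})$ holds.
\end{Lemma}

\begin{proof}
Let $\rho=Lw^{1/(d-\sigma/a)}$, with $L$ a large constant. For $r<2\rho$ we have $u_r(w)\ge w\gtrsim w^{\kappa(a)}\chi_r$. So assume that $r\ge2\rho$.

Mark vertices with the function $h=wI_{\rho,2\rho}$, and let $H=\|h\|_1\asymp w\rho^{-\sigma}$. Let $V$ be the expected total weight of the marked clusters of $\GG_r$. If $W_0$ is increased by $w$, the marks can be realized by edges to $0$. Therefore
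\begin{equation}\label{Vu}
V\le\E[u_r(W+w)]\le u_r(w)+C\chi_r .
\end{equation}
On the other hand, use $1-e^{-x}\ge xe^{-x}$ for each cluster, and then \eqref{spine}. With $m_W=h*A_r(\cdot\,;W)$, this gives
\begin{equation}\label{Vlow}
\begin{split}
V&\ge\sum_yh(y)\,\E\big[W_yW(\CC_r(y));\,\CC_r(y)\text{ is unmarked}\big]\\
&\ge H\chi_r-\E\Big[u_r(W)\sum_zm_W(z)\min\{1,m_W(z)\}\Big].
\end{split}
\end{equation}

Let $a'\in\{a_1,a\}$ and $p=1+a'$. By \eqref{Ibound}, \eqref{chi} and \eqref{crit2},
\[
\|I_{\rho,r}*T_r\|_p\le\|I_{\rho,r}\|_p\,\chi_\rho+\eps_\rho\|T_r-T_\rho\|_p\lesssim\rho^{-d(1-1/p)} .
\]
Also $\|h\|_p\lesssim H\rho^{-d(1-1/p)}$. So \eqref{spr1} gives $\|m_W\|_p\lesssim Hu_\rho(W)\rho^{-d(1-1/p)}$, and
\[
\sum_zm_W(z)\min\{1,m_W(z)\}\le\|m_W\|_p^p\lesssim Hu_\rho(W)\big(H\rho^{-d}u_\rho(W)\big)^{a'} .
\]
We take $a'=a_1$ when $W\ge W^k\chi_\rho$, and $a'=a$ otherwise. We also use $u_r\lesssim u_\rho\chi_r/\chi_\rho$ and $(\mathrm U_k)$. The last term in \eqref{Vlow}, divided by $H\chi_r$, is then at most a constant times
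\[
\chi_\rho^{-1}(H\rho^{-d})^{a_1}\E[W^{2+a_1}]+\chi_\rho(H\rho^{-d}\chi_\rho)^a\,\E[W^{k(2+a)}]
\lesssim\rho^{-\sigma}+\big(w\rho^{\sigma/a-d}\big)^a .
\]
This is small when $L$ is large, so that $V\ge H\chi_r/2$. Since $H\asymp w^{\kappa(a)}\to\infty$, the lemma follows from \eqref{Vu}.
\end{proof}

\begin{Lemma}[A lower bound controls $M$]\label{lem-mag}
For all $h>0$, $M(h)\lesssim h^{1/2}$. If $(\mathrm L_k)$ holds, then also $M(h)\lesssim h^{k/(b-k)}$.
\end{Lemma}

\begin{proof}
Since $M\le\E[W]$, we may assume that $h$ is small.

\emph{The first bound.} Let $\lambda=\lambda_T-\eps$ and fix the weights. Explore $\CC(0)$, examining only pairs that join a vertex already found to one not yet found. We have $x^2e^{-x}\le(1-e^{-x})^2$ for $x\ge0$. So Taylor's formula bounds the relative entropy of the state of the pair $xy$ under $\lambda$, with respect to its state under $\lambda_T$, by $C\eps^2p_{xy}$. Exactly $|\CC(0)|-1$ of the examined pairs are edges. By the chain rule, the relative entropy of the whole exploration is thus at most $C\eps^2\,\E_\lambda[|\CC(0)|\mid(W_x)]$. Changing measure and applying Jensen's inequality gives
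\[
\E_{\lambda_T}\big[e^{-hW(\CC(0))}\mid(W_x)\big]\ge\exp\Big(-(h+C\eps^2)\,\E_\lambda\big[W(\CC(0))\mid(W_x)\big]\Big).
\]
Hence $M(h)\le(h+C\eps^2)\chi(\lambda_T-\eps)$. Take $\eps=h^{1/2}$ and use Proposition \ref{prop-crit}.

\emph{The second bound: choice of scale.} Note that $k\le1$, by \eqref{raw}. Let $w$ be large and let $h=w^{k-b}$. We must show that $M(h)\lesssim w^{-k}$. Fix a small $\eta\in(0,b-2)$, and put
\[
\pi_s=w^{-b}u_s(w)^2/\chi_s .
\]
This is continuous in $s$, and $\pi_1\le w^{2-b}$. By \eqref{raw} and $(\mathrm L_k)$,
\[
w^{2k-b}\chi_s\lesssim\pi_s\lesssim w^{2-b}\chi_s .
\]
So there is a first scale $r$ at which $\pi_r=w^{-\eta}$, and it satisfies $w^{b-2-\eta}\lesssim r^\sigma\lesssim w^b$. If $\eta$ is small enough, \eqref{chi} then gives
\begin{equation}\label{close}
\eps_r\chi_r\le1+o(\pi_r)\qquad(w\to\infty).
\end{equation}
Write $u=u_r(w)$ and $\CC=\CC_r(0)$.

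\emph{Hubs create heavy clusters.} Call $x$ a hub if $w\le W_x\le Lw$. Here $L$ is a constant for which the probability $P$ of being a hub is of order $w^{-b}$. Let $N$ be the number of hubs in $\CC$.

If two hubs are connected in $\GG_r$, there is a power of two $s<r$ such that they are connected in $\GG_{2s\wedge r}$ but not in $\GG_s$. Split a connecting path at its first edge that is not in $\GG_s$, and apply BK. With subadditivity and \eqref{crit2}, this gives
\[
\E[N;\,0\text{ is a hub}]\le P+P^2\sum_s\eps_su_s(Lw)u_{2s\wedge r}(Lw)\lesssim P\Big(1+\sum_s\pi_s\Big)\lesssim P .
\]
In the last step we used that there are $O(\log w)$ terms, each at most $w^{-\eta}$.

For any translation-invariant function $g\ge0$ of the weighted cluster, the mass-transport principle gives $\E[W(\CC)g;\,0\text{ is a hub}]=\E[W_0Ng]$. We apply it with $g=\one\{W(\CC)\ge u/2\}$ and with $g=N/W(\CC)$. By the Cauchy--Schwarz inequality,
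\begin{align*}
(Pu/2)^2&\le\E\big[W_0N;\,W(\CC)\ge u/2\big]^2\\
&\le\E\big[W_0W(\CC);\,W(\CC)\ge u/2\big]\;\E\big[N;\,0\text{ is a hub}\big].
\end{align*}
Therefore
\begin{equation}\label{heavy}
\E\big[W_0W(\CC);\,W(\CC)\ge u/2\big]\gtrsim w^{-b}u^2=\pi_r\chi_r .
\end{equation}

\emph{Conclusion.} Let $h'=h+\eps_rM(h)$. If $h'<1/u$, then $M(h)\le1/(\eps_ru)\le\chi_r/u\lesssim w^{-k}$. Otherwise, use \eqref{burgers}, \eqref{heavy} and the bound $1-e^{-x}\le(1-c)x$ for $x\ge1/2$. They give
\[
M(h)\le M_r(h')\le(1-c\pi_r)\chi_rh'=(1-c\pi_r)\big(\chi_rh+\eps_r\chi_rM(h)\big).
\]
By \eqref{close}, this implies $M(h)\lesssim\chi_rh/\pi_r=w^k(\chi_r/u)^2\lesssim w^{-k}$.
\end{proof}

\begin{Lemma}[A bound on $M$ gives an upper bound]\label{lem-up}
Suppose that $a\ge a_1$ and that $M(h)\lesssim h^{1/(1+a)}$ for all $h>0$. Then $(\mathrm U_k)$ holds for every $k>\kappa(a)$.
\end{Lemma}

\begin{proof}
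By \eqref{raw}, we may assume that $w$ is large. Fix a small $\eta>0$, and let $\rho$ be a power of two with $\rho\asymp w^{1/(d-\sigma/a)-\eta}$. We claim that $u_\rho(w)\lesssim w$. The lemma follows from this. Indeed, $u_r(w)\lesssim w$ for $r\le\rho$ by monotonicity, and $u_r(w)\lesssim w\rho^{-\sigma}\chi_r$ for $r\ge\rho$ by \eqref{crit2}.

For $s=1,2,4,\dots,\rho$, put $h_s=\lambda w(s/2)^{-\alpha}\one_{\Lambda_s}$, so that $\lambda wJ_\rho\le\sum_sh_s$. Let $V_s$ be the expected total weight of the clusters of $\GG_s$ that are marked when we use $h_s$. Apart from $0$ itself, the cluster of the hub consists of the clusters of $\GG_\rho\setminus\{0\}$ adjacent to $0$. So the last part of Lemma \ref{lem-spr} gives
\[
u_\rho(w)\le w+\sum_s(1+\eps_s\chi_\rho)V_s\lesssim w+\sum_s(\rho/s)^\sigma V_s .
\]
A vertex $v$ contributes at most $M(\|h_s\|_\infty)$ to $V_s$, and also at most $(h_s*T_s)(v)$. Use the first bound for $|v|\le s\log^2w$, and the second bound for all other $v$. By Lemma \ref{lem-loc}, the latter vertices contribute $O(we^{-c\log^2w})$ in total. Thus
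\[
V_s\lesssim1+(s\log^2w)^d\,(ws^{-\alpha})^{1/(1+a)} .
\]
By \eqref{room}, $d-\sigma-\alpha/(1+a)>0$, so the sum over $s$ of the second terms is dominated by $s=\rho$. We obtain
\[
u_\rho(w)\lesssim w+\rho^\sigma+w(\log w)^{2d}\big(\rho^{d-\sigma/a}/w\big)^{a/(1+a)}\lesssim w .\qedhere
\]
\end{proof}

We now close the argument. Define
\[
k^+=\inf\{k:(\mathrm U_k)\text{ holds}\},\qquad k^-=\sup\{k:(\mathrm L_k)\text{ holds}\}.
\]

\begin{Proposition}[The bounds meet]\label{prop-fix}
We have $k^+=k^-=\kappa(a_*)$ and $\mathsf a(\kappa(a_*))=a_*$. Moreover, $M(h)\lesssim h^{1/(1+a)}$ for every $a>a_*$ and for $a=1$.
\end{Proposition}

\begin{proof}
Lemma \ref{lem-low} with $k=1$ and $a=a_1$ shows that $k^->0$. Letting $r\to\infty$ and then $w\to\infty$ shows that $k^-\le k^+\le1$. Put $a^-=\mathsf a(k^+)$ and $a^+=\mathsf a(k^-)$, so that $a_0\le a^-\le a^+\le1$.

Lemma \ref{lem-low} gives $k^-\ge\kappa(a^-)$. Lemma \ref{lem-mag} gives $M(h)\lesssim h^{1/(1+a)}$ for $a=1$ and for every $a>a^+$. Lemma \ref{lem-up} then gives $k^+\le\kappa(a^+)$. Since $\mathsf a$ is non-increasing, the map $\Phi=\mathsf a\circ\kappa$ satisfies
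\begin{equation}\label{sandwich}
\Phi(a^+)\le a^-\le a^+\le\Phi(a^-).
\end{equation}

Let $X(a)=a(d/\sigma-1)-1$, and note that $X(a)>1$ for $a\ge a_0$. A direct computation gives $\Phi=\min\{1,F\}$, where
\[
F(a)=b-2+\frac{ba}{X(a)},\qquad F'(a)=-\frac b{X(a)^2},\qquad X(F(a))=X(b-2)+b+\frac b{X(a)} .
\]
The equation $F(a)=a$ is \eqref{quad}. In terms of $X$ it is a quadratic equation with one positive and one negative root. So $\bar a$ is its only solution with $X(a)>0$.

If $F(1)\ge1$, which is equivalent to $\tau\ge\tau_*$, then $\bar a\ge1$ and $\Phi=1$ on $[a_0,1]$. In this case $a^-=a^+=1=a_*$.

If $F(1)<1$, then $b<3$, and $a^-\ge F(1)$ by \eqref{sandwich}. For $a\ge F(1)$ we have $X(a)>1+b>3$, and so $|F'(a)|<1/3$. Now \eqref{sandwich} gives $a^+-a^-\le(a^+-a^-)/3$. Hence $a^-=a^+$ is a fixed point of $\Phi$. It is not $1$, so it equals $\bar a=a_*$.

In both cases, $\kappa(a_*)\le k^-\le k^+\le\kappa(a_*)$.
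\end{proof}

\section{The critical exponents: Proof of Theorem \ref{thm-main}}\label{sec-end}

We prove Theorem \ref{thm-main} with $\lambda_T$ in place of $\lambda_c$. The resulting estimate \eqref{exp-beta} shows that $\theta(\lambda)>0$ for every $\lambda>\lambda_T$. So $\lambda_T=\lambda_c$, and Theorem \ref{thm-hub} then follows from Propositions \ref{prop-crit} and \ref{prop-fix}.

Equation \eqref{exp-gamma} follows from Proposition \ref{prop-crit} and \eqref{unweighted}. For the other two exponents, fix $a\in[a_1,a_*)$. By Proposition \ref{prop-fix}, there is a $k$ such that
\begin{equation}\label{choice}
(\mathrm U_k)\text{ holds and }k(2+a)<b .
\end{equation}
If $\tau>\tau_*$, then $3\kappa(1)<b$, and \eqref{choice} is also available for $a=1$. Taking $h=1/S$ in \eqref{spine}, we obtain for all $\lambda$, $r$ and $S$ that
\begin{equation}\label{size}
\E\big[W_0W(\CC_r(0));\,W(\CC_r(0))>S\big]\lesssim\E\big[u_r(W)^2\min\{1,u_r(W)/S\}\big].
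\end{equation}

\subsection{The cluster size at criticality}

Let $\lambda=\lambda_T$, and let $a'>a_*$ or $a'=1$. By Proposition \ref{prop-fix},
\begin{equation}\label{tailup}
\prob(|\CC(0)|\ge n)\lesssim M(1/n)\lesssim n^{-1/(1+a')} .
\end{equation}
By \eqref{choice}, the right-hand side of \eqref{size} is $O(1+\chi_r^{2+a}S^{-a})$. Given a large $S$, choose $r$ such that $S=L\chi_r^{1+1/a}$, with $L$ a large constant. Then \eqref{size} and \eqref{unweighted} give
\[
\E\big[|\CC(0)|\wedge S\big]\ge\E\big[|\CC_r(0)|;\,W(\CC_r(0))\le S\big]\gtrsim\chi_r\asymp S^{a/(1+a)} .
\]
On the other hand, \eqref{tailup} gives
\[
\E\big[|\CC(0)|\wedge S\big]\le Cn^{a'/(1+a')}+S\,\prob(|\CC(0)|\ge n).
\]
Choose $S$ such that $S^{a/(1+a)}$ is a large constant times $n^{a'/(1+a')}$. Then $\prob(|\CC(0)|\ge n)\gtrsim S^{-1/(1+a)}$. Letting $a\uparrow a_*$ and $a'\downarrow a_*$ proves \eqref{exp-delta}. When $\tau>\tau_*$, the choice $a=a'=1$ proves the last statement of the theorem.

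\subsection{The percolation probability}

Let $m(\lambda)=\E_\lambda[W_0;\,|\CC(0)|=\infty]$. Degrees are finite almost surely. So a vertex in an infinite cluster has a neighbor that is connected to infinity without using that vertex. Hence $\prob(|\CC(0)|=\infty\mid W_0=w)\lesssim wm$, and
\[
m\le w_0\theta+Cm\,\E[W^2;W>w_0].
\]
Taking $w_0$ large shows that $m\asymp\theta$.

\paragraph{Upper bound.} Apply \eqref{burgers} with $K=\lambda_TJ$ and $I=\eps J$, and let $h\downarrow0$. For $a'>a_*$, Proposition \ref{prop-fix} shows that $m=m(\lambda_T+\eps)$ satisfies $m\lesssim(\eps m)^{1/(1+a')}$. Thus $\theta(\lambda_T+\eps)\lesssim\eps^{1/a'}$.

\paragraph{Lower bound: choice of parameters.} Fix a small $\eta<\min\{\eta_1,\sigma\}$, and let $r\to\infty$. Increase $\lambda$ from $\lambda_T$ until $\chi_r(\lambda)=r^{\sigma+\eta}$. The scale $r$ stays good while we do so. By Proposition \ref{prop-good}, $1/\chi_r$ decreases at a rate of at least $c$, and it starts from a value of order $r^{-\sigma}$. So we stop at some
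\[
\lambda\le\lambda_T+Cr^{-\sigma}.
\]
We keep this $\lambda$ and write $\chi_r=r^{\sigma+\eta}$. By \eqref{spr1}, $u_r(w)$ is at most $1+Cr^{-\sigma}\chi_r$ times its value at $\lambda_T$. Hence $u_r(w)\lesssim r^\eta w+w^k\chi_r$.

Choose a power of two $S$ and an integer $R$ with
\[
S\asymp\chi_r^{1+1/a}\log r,\qquad R\asymp\xi_r\log^2r=r^{1+\eta/2}\log^2r .
\]
The right-hand side of \eqref{size} is then $O(r^{2\eta}+\chi_r^{2+a}S^{-a})=o(\chi_r)$. By $\sigma<2$ and by \eqref{room}, respectively, the quantities
\begin{equation}\label{poly}
\chi_rR^{-\sigma}\qquad\text{and}\qquad R^d\chi_r/S^2
\end{equation}
both grow at least like a positive power of $r$.

\paragraph{The clusters in a box.} Let $B$ be a box of side $R$. Let $x_1,x_2,\dots$ be the weights of the clusters of $\GG_r$ restricted to $B$, and put
\[
Q=\sum_ix_i\min\{x_i,S\}.
\]
Let $v\in B$ be at distance at least $R/4$ from the complement of $B$. By BK, \eqref{raw} and Lemma \ref{lem-loc}, the connections from $v$ that cannot be made inside $B$ contribute to $\E[W_vW(\CC_r(v))]$ at most
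\[
\sum_{z\notin B}\E\big[A_r(v-z;W)u_r(W)\big]\lesssim\chi_r\sum_{|x|\ge R/4}\Theta_r(x)\lesssim\chi_r^2e^{-c\log^2r}.
\]
Together with \eqref{size}, this shows that $\E[Q]\gtrsim R^d\chi_r$.

The variable $Q$ is increasing in the vertices, edges and weights, and the graph outside a given cluster is stochastically smaller than an unconditioned one. So the terms with $i\ne j$ contribute at most $\E[Q]^2$ to $\E[Q^2]$. It follows that
\[
\operatorname{Var}(Q)\le S^2\,\E\sum_ix_i^2\le S^2R^d\chi_r .
\]
By \eqref{poly} and Chebyshev's inequality, $Q\gtrsim R^d\chi_r$ with probability tending to one.

\paragraph{A heavy cluster in the box.} Divide the clusters into \emph{units} as follows. A cluster with $y\le x_i<2y$, where $y<S$ is a power of two, is one unit of size $y$. A cluster with $x_i\ge S$ is $\lfloor x_i/S\rfloor$ units of size $S$. If $n_y$ is the number of units of size $y$, then $Q\le4\sum_yn_yy^2$. So, with probability tending to one, some $y\le S$ satisfies
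\[
n_yy^2\gtrsim R^d\chi_r/\log r .
\]
Now add the edges of $\GG_\infty$ inside $B$ that are not in $\GG_r$. Since $I_{r,\infty}\gtrsim R^{-\alpha}$ at these distances, the connections among the units of size $y$ dominate an Erd\H{o}s-R\'enyi random graph with $n_y$ vertices and edge probability $q=1-\exp(-cy^2R^{-\alpha})$. By \eqref{poly}, $n_yq\to\infty$. Hence, with probability tending to one, at least half of these units lie in a single component. So the graph $\GG_\infty$ restricted to $B$ has, with probability tending to one, a cluster of weight at least
\[
\ell=\frac{cR^d\chi_r}{S\log r}.
\]

\paragraph{Joining the boxes.} Tile $\Z^d$ by translates $B+Ri$, $i\in\Z^d$. Call a box open if it contains such a cluster, and choose one such cluster in every open box. Different boxes are open independently. Given all weights and all edges inside boxes, the chosen clusters in boxes $i$ and $j$ are adjacent with probability at least
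\[
1-\exp\big(-c\,\ell^2R^{-\alpha}|i-j|^{-\alpha}\big),
\]
independently over pairs. By \eqref{poly}, $\ell^2R^{-\alpha}\to\infty$. So, by (NS), the probability that $B$ is open and its chosen cluster is connected to infinity stays bounded away from zero. By translation invariance,
\[
\theta(\lambda_T+Cr^{-\sigma})\gtrsim m(\lambda)\gtrsim\frac{\ell}{R^d}\gtrsim\frac{r^{-(\sigma+\eta)/a}}{\log^2r}.
\]
Letting $\eta\downarrow0$ and $a\uparrow a_*$ gives the lower bound in \eqref{exp-beta}. This completes the proofs of Theorems \ref{thm-main} and \ref{thm-hub}.\qed

\subsection{Proof of Corollary \ref{cor-main}}

The range in (i) is non-empty because $\sigma<d/6$. So conditions (b) and (c) hold in both ranges. In case (i) we have $a_*<1$, and Proposition \ref{prop-fix} gives $2+a_*=b/\kappa(a_*)$. Since $\kappa(a_*)<1-\sigma/(d+\sigma)=d/\alpha$, it follows that $\delta+1>b\alpha/d=\gamma$.

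For (ii), write $\tau_*=1+3(d-2\sigma)/(d-\sigma)$. The range is non-empty because $(d-2\sigma)(d+\sigma)<d(d-\sigma)$. The upper bound on $\tau$ is equivalent to $\gamma<3$, so that $\E[D^3]=\infty$. The estimate on the cluster size is the last statement of Theorem \ref{thm-main}.\qed

\end{document}
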